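\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PW}{\mathrm{PW}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tp}{top}

\title{The zero set of a stationary Gaussian process, and reconstruction of the path at the Landau rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
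We determine when a smooth stationary Gaussian process can be recovered from its zero crossings. If the spectral density is bounded and lower semicontinuous, then the zeros determine the path up to sign if and only if their intensity, given by Rice's formula, is at least the Lebesgue measure of the spectrum. The spectrum may consist of any number of bands, equality is allowed, and the same criterion holds for crossings of any level. For flat band-pass noise, reconstruction is possible exactly up to a bandwidth of $\log_2\frac{7+\sqrt{33}}{4}\approx1.67$ octaves.
\end{abstract}

\section{Introduction and main result}

Let $(X_t;t\in\R)$ be a centered stationary Gaussian process with
\[
\E[X_sX_t]=\int_\R e^{2\pi i\xi(t-s)}f(\xi)\,d\xi ,\qquad \int_\R f(\xi)\,d\xi=1 .
\]
A hard limiter keeps only the sign of $X$. Up to one bit, its output is the zero set. Whether such data represent a signal is an old problem of communication theory, see Bond and Cahn \cite{BC}, Bar-David \cite{BD} and Logan \cite{Logan}. For Gaussian noise it reads as follows.

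\begin{question}\label{q}
For which spectral densities $f$ does the set $\{t;X_t=0\}$ determine $X$ up to sign?
\end{question}

Our standing assumption is that
\begin{equation}\label{H}
f\text{ is even, bounded and lower semicontinuous, and }\int_\R\xi^6f(\xi)\,d\xi<\infty .
\end{equation}
Then $X$ has $C^2$ paths. The \emph{spectrum} $S:=\{f>0\}$ is open, and $f$ is bounded away from $0$ on compact subsets of $S$. Flat spectra on bounded open sets satisfy \eqref{H}.

Fix a level $u\in\R$ and let $Z:=\{t;X_t=u\}$. Two rates are attached to the problem. The first is the intensity of $Z$, which by Rice's formula \cite{Rice} equals
\begin{equation}\label{rice}
\lambda:=2e^{-u^2/2}\Big(\int_\R\xi^2f(\xi)\,d\xi\Big)^{1/2}.
\end{equation}
The second is the \emph{Landau rate} $|S|$, the Lebesgue measure of $S$. Stable sampling of functions with spectrum $S$ requires at least this density of samples \cite{Landau}. Question \ref{q} is settled by comparing the two.

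\begin{theorem}\label{main}
Assume \eqref{H}.
\begin{enumerate}
\item If $\lambda\ge|S|$, there is a measurable map $\Phi$ such that almost surely $X=\Phi(Z)$ when $u\neq0$, and $X=\sgn(X_0)\Phi(Z)$ when $u=0$.
\item If $\lambda<|S|$, then almost surely the conditional distribution of $X_0$ given $Z$ has no atoms.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{band}
Let $f$ be constant on $\{a<|\xi|<b\}$ and zero elsewhere, where $0<a<b$. Then the zeros determine $X$ up to sign if and only if $b/a\le(7+\sqrt{33})/4$.
\end{corollary}

Indeed, here $\lambda^2=4(a^2+ab+b^2)/3$ and $|S|=2(b-a)$, so the criterion becomes $2b^2-7ab+2a^2\le0$. Reconstruction does not require a spectral gap at the origin. For instance, if $f$ is flat on $(-5,-4)\cup(-1,1)\cup(4,5)$, the criterion holds exactly for $u^2\le\log(31/12)$.

The closest earlier result is that of Logan \cite{Logan}. He proved that a band-pass signal narrower than one octave is determined up to a constant by its zero crossings, provided that it shares no zeros with its Hilbert transform other than real simple ones. Given two signals with the same zeros, he forms the $2\times2$ determinant of their positive and negative frequency parts. It vanishes at the common zeros, and its own zeros have density at most $|S|$ unless it vanishes identically. The idea of using Rice's rate in this count, and the resulting figure of about $1.67$ octaves, go back to the work on early vision of Marr, Ullman and Poggio \cite{MUP}. Thus sufficiency for a single pair of bands, under strict inequality, should be credited to these authors. To our knowledge, the necessity, the case of equality and the treatment of general spectra are new. With more than two bands, two signals do not provide a determinant, and a different argument is needed.

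For $A\subset\R$ of finite measure, let $\PW(A)$ be the space of functions $g(t)=\int_A\hat g(\xi)e^{2\pi i\xi t}d\xi$ with $\hat g\in L^2(A)$. It is a closed subspace of $L^2(\R)$. For $N\subset\R$, set
\[
V(A,N):=\{g\in\PW(A);\ g=0\text{ on }N\}.
\]
Give the points of $Z$ independent uniform marks in $[0,1]$, and let $Z_p$ be the set of points with mark at most $p$. The \emph{mean dimension} of $V(A,Z_p)$ is $\dim V(A,Z_p):=\E K(0,0)$, where $K$ is its reproducing kernel. The main step towards Theorem \ref{main} is that crossings impose as many independent conditions as they possibly can.

\begin{theorem}\label{dim}
Assume \eqref{H} and $|S|<\infty$. For all $p\in[0,1]$,
\[
\dim V(S,Z_p)=(|S|-p\lambda)_+ .
\]
In particular, $V(S,Z)=\{0\}$ almost surely if and only if $\lambda\ge|S|$.
\end{theorem}

Density alone does not give this. For a spectrum with gaps, an arithmetic progression of density larger than $|S|$ can fail to be a set of uniqueness, because of aliasing. See Olevskii and Ulanovskii \cite{OU} for sampling with disconnected spectra. Moreover, $Z$ is itself a level set of a function with spectrum $S$.

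Some related work should be mentioned. Ghosh \cite{Ghosh} proved completeness of random exponentials at the critical density for the sine process. For trigonometric polynomials, the analog of Theorem \ref{dim} is the general position theorem for hyperplane sections of a curve \cite[Chapter III]{ACGH}. We do not use that theorem, but our comparison of nested spectra is modeled on the Harder--Narasimhan filtration of a vector bundle \cite{HN}. The dimension calculus is the standard one for equivariant random operators, see Connes \cite{Connes} and Aldous and Lyons \cite{AL}.

\medskip
\noindent\textbf{Organization of the paper:}
\begin{itemize}
\item Section \ref{s2} uses the Palm distributions of $Z$ to show that, given $Z_p$, the path remains free wherever the linear constraints leave it free.
\item Section \ref{s3} computes the mean dimension by revealing the crossings gradually, and proves Theorem \ref{dim}.
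\item Section \ref{s4} deduces Theorem \ref{main} by a convexity argument, and applies it to one-bit sampling.
\end{itemize}

\section{The path given part of its level set}\label{s2}

We work on the canonical space of the marked path. Since $X$ has a spectral density, it is mixing \cite{Mar}, and independent marking preserves this. So translation-invariant events have probability $0$ or $1$.

A \emph{band system} is a union $A=\bigcup_{j=1}^n[a_j,b_j]\subset S$ of finitely many disjoint compact intervals of positive length. It need not be symmetric. A real number $t$ is a \emph{base point} of $V\subset\PW(A)$ if every $g\in V$ vanishes at $t$, or equivalently if $K(t,t)=0$. Elements of $\PW(A)$ are entire, so a nonzero subspace has a locally finite set of base points.

Subsection \ref{s21} collects two standard facts about crossings. Subsection \ref{s22} contains the main estimate.

\subsection{Transversality and Palm distributions}\label{s21}

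Put $D_t:=|X_t-u|+|X'_t|$.

\begin{lemma}\label{trans}
Almost surely, $\kappa:=\inf_t(1+|t|)^2D_t>0$ and $\Sigma:=\sum_{z\in Z}(1+|z|)^{-2}<\infty$.
\end{lemma}

\begin{proof}
On $[0,1]$, the function $D$ is Lipschitz with constant $M:=\max_{[0,1]}(|X'|+|X''|)$, which has finite moments of all orders. Let $\eta\le1/2$. If $\min_{[0,1]}D\le\eta$ and $M\le\eta^{-1/4}$, then $D\le2\eta$ on a subinterval of length $\eta^{5/4}$. Since $(X_t,X_t')$ has a bounded density, $\P(D_t\le2\eta)\le C\eta^2$. Markov's inequality gives
\[
\P\Big(\min_{[0,1]}D\le\eta\Big)\le C\eta^{3/4}+\eta\,\E M^4 .
\]
Hence $D$ never vanishes. Taking $\eta=k^{-2}$ on $[k,k+1]$, the Borel--Cantelli lemma yields $\kappa>0$. Finally, $\E\Sigma=2\lambda$.
\end{proof}

In particular, $X-u$ changes sign at every point of $Z$. For a finite set $\zeta\subset\R$, the vector $(X_z;z\in\zeta)$ is nondegenerate. Let $\rho(\zeta)$ be its density at $(u,\dots,u)$, and let $\gamma_\zeta$ be the Gaussian law of $X$ conditioned to equal $u$ on $\zeta$. The Kac--Rice formula with weights \cite[Chapters 3 and 6]{AW} identifies the Palm distributions of $Z$: for measurable $F\ge0$ and $k\ge1$,
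\[
\E\sum_{\zeta\subset Z,\ \#\zeta=k}F(\zeta,X)=\int_{z_1<\dots<z_k}\rho(\zeta)\int F(\zeta,w)\prod_{z\in\zeta}|w'(z)|\,\gamma_\zeta(dw)\,dz_1\cdots dz_k .
\]
Let $N_T(w)$ be the number of solutions of $w=u$ in $[-T,T]$. Given $X$, a set $\zeta\subset Z\cap[-T,T]$ equals $Z_p\cap[-T,T]$ with probability $p^{\#\zeta}(1-p)^{N_T(X)-\#\zeta}$. Therefore the conditional law of $X$ given $Z_p\cap[-T,T]=\zeta$ is
\begin{equation}\label{palm}
Q_\zeta(dw)\ \propto\ (1-p)^{N_T(w)-\#\zeta}\prod_{z\in\zeta}|w'(z)|\ \gamma_\zeta(dw),
\end{equation}
with the convention $0^0=1$.

\subsection{Absence of atoms away from base points}\label{s22}

\begin{proposition}\label{free}
Let $A$ be a band system and $p\in[0,1]$. Let $\tau$ and $a$ be real random variables measurable with respect to $Z_p$. Then
\[
\P\big(X_\tau=a\text{ and $\tau$ is not a base point of }V(A,Z_p)\big)=0 .
\]
\end{proposition}

\begin{proof}
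The idea is to move the path in a direction which preserves $Z_p$, and to bound the resulting change in \eqref{palm} uniformly in $T$.

\emph{Step 1: the direction.} The $\delta$-neighborhood of $A\cup(-A)$ is relatively compact in $S$ for some $\delta>0$. Fix a real Schwartz function $\varphi$ with $\varphi(0)=1$ and with spectrum in $(-\delta,\delta)$. With $K$ the kernel of $V(A,Z_p)$, define
\[
g(t):=\varphi(t-\tau)\,\mathrm{Re}\,K(t,\tau).
\]
This real function is $Z_p$-measurable, vanishes on $Z_p$, and satisfies $g(\tau)=K(\tau,\tau)$. Its spectrum is a compact subset of $S$, so its Cameron--Martin norm $\|g\|_H:=(\int_S|\hat g|^2/f)^{1/2}$ is finite. Since $K(\cdot,\tau)$ and its derivative are bounded,
\[
\|g\|_*:=\|g\|_H+\sup_t\,(1+|t|)^4\big(|g(t)|+|g'(t)|\big)<\infty .
\]

\emph{Step 2: a finite window.} Let $\zeta:=Z_p\cap[-T,T]$. Sample $(\tilde g,\tilde\tau,\tilde a)$ from the conditional law of $(g,\tau,a)$ given $\zeta$, conditionally independently of the marked path. Then $\tilde g$ has the law of $g$ and vanishes on $\zeta$. The law of $X$ given $(\zeta,\tilde g,\tilde\tau,\tilde a)$ is $Q_\zeta$. Moreover,
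\begin{equation}\label{conv}
(\tilde\tau,\tilde a,\tilde g(\tilde\tau))\longrightarrow(\tau,a,g(\tau))\quad\text{in probability as }T\to\infty .
\end{equation}
To see this, let $Y$ be the arctangent of one coordinate on the right, and $\tilde Y$ its counterpart on the left. Then $\E(Y-\tilde Y)^2=2\,\E\Var(Y\mid\zeta)$, which tends to $0$ by martingale convergence.

\emph{Step 3: a density bound.} For $R\ge1$, let $G$ be the event that
\begin{gather*}
\|\tilde g\|_H\le R,\qquad \tilde g(\tilde\tau)\ge1/R,\qquad \sum_{z\in\zeta}(1+|z|)^{-2}\le R,\qquad|\tilde g(\pm T)|<|X_{\pm T}-u|,\\
|\tilde g(t)|+|\tilde g'(t)|<R(1+|t|)^{-2}D_t\quad\text{for all }t .
\end{gather*}
We claim that for every $\eta>0$,
\begin{equation}\label{anti}
\P\big(G,\ |X_{\tilde\tau}-\tilde a|\le\eta\big)\le12R^3\eta .
\end{equation}
Condition on $(\zeta,\tilde g,\tilde\tau,\tilde a)$ with $\tilde g\ne0$. The Gaussian linear functional associated with $\tilde g$ is independent of $(X_z;z\in\zeta)$, because $\tilde g$ vanishes on $\zeta$. So $\gamma_\zeta$ is the law of $W+\beta\tilde g$, where $\beta$ is centered normal with variance $\|\tilde g\|_H^{-2}$ and is independent of the process $W$. By \eqref{palm}, under $Q_\zeta$ the conditional density of $\beta$ given $W$ is proportional to
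\[
\psi(\beta):=e^{-\beta^2\|\tilde g\|_H^2/2}\,(1-p)^{N_T(W+\beta\tilde g)-\#\zeta}\prod_{z\in\zeta}|W'(z)+\beta\tilde g'(z)| .
\]
Take a value of $\beta$ for which $X=W+\beta\tilde g$ satisfies $G$. Let $|s|\le s_0:=1/(2R^2)$ with $s\beta\le0$. We compare the three factors at $\beta+s$ and at $\beta$.
\begin{itemize}
\item The ratio of the Gaussian factors is at least $e^{-s_0^2R^2/2}\ge e^{-1/8}$.
\item For $|s'|\le s_0$, the function $X+s'\tilde g-u$ has no double zero and does not vanish at $\pm T$. Hence $N_T(X+s\tilde g)=N_T(X)$.
\item At $z\in\zeta$ we have $D_z=|X'_z|$. So the ratio of the products is at least $1-s_0R\sum_{z\in\zeta}(1+|z|)^{-2}\ge1/2$.
\end{itemize}
Thus $\psi\ge\psi(\beta)/3$ on an interval of length $s_0$, and the normalized density at $\beta$ is at most $6R^2$. When $\tilde g(\tilde\tau)\ge 1/R$, the inequality $|X_{\tilde\tau}-\tilde a|\le\eta$ confines $\beta$ to an interval of length at most $2R\eta$. This proves \eqref{anti}.

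\emph{Step 4: the limit.} Put
\[
\varepsilon(R):=\P(\|g\|_*>\sqrt R)+\P(\kappa\le1/\sqrt R)+\P(\Sigma>R).
\]
By Lemma \ref{trans}, $\varepsilon(R)\to0$ as $R\to\infty$. Outside an event of probability $\varepsilon(R)$, the first, third and last conditions of $G$ hold, and $|\tilde g(\pm T)|\le\sqrt R\,T^{-4}$. Since $X_{\pm T}$ is standard normal, the fourth condition then fails with probability tending to $0$ as $T\to\infty$. By \eqref{conv}, \eqref{anti} and continuity of $X$,
\[
\P\big(X_\tau=a,\ g(\tau)>2/R\big)\le\varepsilon(R)+12R^3\eta .
\]
Let $\eta\to0$, and then $R\to\infty$.
\end{proof}

\section{The mean dimension of functions vanishing at the crossings}\label{s3}

We now increase $p$ and follow the dimension of $V(A,Z_p)$. A newly revealed crossing lowers the dimension unless it is a base point, so the task is to exclude such coincidences. Subsection \ref{s31} makes the first statement precise. Subsection \ref{s32} gives two deterministic lemmas on base points. They are combined with Proposition \ref{free} in Subsection \ref{s33}.

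\subsection{Mass transport and the effect of new crossings}\label{s31}

Consider the Hilbert spaces $L^2(\R)$ and $\ell^2(N)$, where $N$ is a random subset of $Z$. In this subsection, random sets, subspaces and operators are measurable and equivariant under integer translations. Let $\chi_k$ denote multiplication by the indicator of $[k,k+1)$. For a positive operator $T$, put $\Tr T:=\E\tr(\chi_0T\chi_0)$. For a bounded operator $B$ between two such spaces, stationarity gives the mass transport identity
\[
\Tr B^*B=\sum_k\E\|\chi_kB\chi_0\|_{HS}^2=\sum_k\E\|\chi_0B\chi_{-k}\|_{HS}^2=\Tr BB^* .
\]

Define $\dim V$ as the trace of the orthogonal projection onto $V$. This agrees with the definition in the introduction. We have $\dim\PW(A)=|A|$ and $\dim\ell^2(N)=\E\#(N\cap[0,1))$, and $\dim V=0$ only if $V=\{0\}$ almost surely. Applying the identity to the partial isometry in the polar decomposition of an operator $B$ defined on $V$, we get
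\begin{equation}\label{rank}
\dim V=\dim\ker B+\dim\overline{\mathrm{ran}}\,B .
\end{equation}

For bounded $A$, the bound $\max_{[k,k+1]}|g|^2\le2\int_k^{k+1}(|g|^2+|g'|^2)$ and Plancherel's theorem give
\begin{equation}\label{PP}
\sum_k\max_{[k,k+1]}|g|^2\le C_A\|g\|_2^2\qquad\text{for }g\in\PW(A).
\end{equation}
Write $m(z)$ for the number of points of $Z$ in $[\lfloor z\rfloor,\lfloor z\rfloor+1)$.

\begin{lemma}\label{deriv}
Let $A$ be a band system and $d(p):=\dim V(A,Z_p)$.
\begin{enumerate}
\item We have $d(0)=|A|$, and $0\le d(p)-d(p+h)\le\lambda h$ for $0\le p\le p+h\le1$.
\item Let $p<1$. If almost surely no point of $Z\setminus Z_p$ is a base point of $V(A,Z_p)$, then $d$ has right derivative $-\lambda$ at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V:=V(A,Z_p)$, with kernel $K$. By \eqref{PP}, the map $g\mapsto(g(z)/\sqrt{m(z)})_z$ is bounded from $V$ to $\ell^2(Z_{p+h}\setminus Z_p)$. Its kernel is $V(A,Z_{p+h})$, so the first part follows from \eqref{rank}.

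For the second part, let
\[
Z^M:=\{z\in Z\setminus Z_p;\ K(z,z)\ge1/M\text{ and }m(z)\le M\},\qquad \lambda_M:=\E\#(Z^M\cap[0,1)).
\]
By assumption, $\lambda_M\uparrow(1-p)\lambda$ as $M\to\infty$. Given $(X,Z_p)$, the set $N:=Z^M\cap Z_{p+h}$ retains each point of $Z^M$ independently with probability $q:=h/(1-p)$. From \eqref{PP},
\begin{equation}\label{bessel}
\sum_{z\in Z^M}\frac{|g(z)|^2}{K(z,z)}\le C_AM^2\|g\|_2^2\qquad\text{for }g\in V .
\end{equation}
So $Bg:=(g(z)/\sqrt{K(z,z)})_{z\in N}$ defines a bounded operator from $V$ to $\ell^2(N)$, and its kernel contains $V(A,Z_{p+h})$.

The operator $\Gamma:=BB^*$ has entries $K(z,z')/\sqrt{K(z,z)K(z',z')}$. Its diagonal entries equal $1$, so $\Tr\Gamma=q\lambda_M$. Apply \eqref{bessel} to the unit vectors $K(\cdot,z')/\sqrt{K(z',z')}$, and note that two distinct points are both retained with probability $q^2$. This yields
\[
\Tr\Gamma^2\le q\lambda_M(1+qC_AM^2).
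\]
By the Cauchy--Schwarz inequality, $(\Tr\Gamma)^2\le\Tr\Gamma^2\cdot\dim\overline{\mathrm{ran}}\,\Gamma$. Since $B$ and $\Gamma$ have the same closed range, \eqref{rank} gives
\[
d(p)-d(p+h)\ge\frac{q\lambda_M}{1+qC_AM^2}.
\]
Divide by $h$, let $h\downarrow0$ and then $M\to\infty$. Together with the first part, this proves the claim.
\end{proof}

\subsection{Spaces of full rank}\label{s32}

Fix a band system $A=\bigcup_{j=1}^n[a_j,b_j]$. Every $g\in\PW(A)$ is uniquely a sum $g_1+\dots+g_n$ with $g_j\in\PW([a_j,b_j])$. Write $\mathbf g:=(g_1,\dots,g_n)$. A subspace $V\subset\PW(A)$ has \emph{full rank} if it contains $g^1,\dots,g^n$ such that the entire function $\det(g^i_j(t))_{i,j}$ is not identically zero. For $0\le\delta<\min_j(b_j-a_j)$, set
\[
A_\delta:=\bigcup_{j=1}^n[a_j,b_j-\delta].
\]

\begin{lemma}\label{full}
Let $N\subset\R$. If $V(A,N)$ has full rank, then it has no base point outside $N$.
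\end{lemma}

\begin{proof}
Let $t_0\in\R\setminus N$. Choose $g^1,\dots,g^n\in V(A,N)$ whose determinant has the smallest possible order of vanishing at $t_0$. Suppose that this order is positive. After an invertible linear change of these functions, we may assume $\mathbf g^1(t_0)=0$. By the Paley--Wiener theorem, $g^1_j(t)/(t-t_0)$ belongs to $\PW([a_j,b_j])$ for every $j$. The sum of these functions still vanishes on $N$, because $t_0\notin N$. Replacing $g^1$ by this sum lowers the order, a contradiction.

Hence the vectors $\mathbf g^i(t_0)$ span $\mathbb C^n$. They cannot all have coordinate sum zero, so $g^i(t_0)\ne0$ for some $i$.
\end{proof}

For $j\le n$, let $\pi_j$ be the orthogonal projection onto $\PW\big(\bigcup_{i\ne j}[b_i-\delta,b_i]\big)$. If the rank is not full, shortening $n-1$ suitable bands automatically shortens the last one.

\begin{lemma}\label{notfull}
If $V\subset\PW(A)$ does not have full rank, there is $j$ such that $V\cap\ker\pi_j=V\cap\PW(A_\delta)$.
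\end{lemma}

\begin{proof}
Let $r<n$ be the largest size of a minor, not identically zero, of a matrix whose rows are vectors $\mathbf g$ with $g\in V$. Border such a minor with one further column and with the row $\mathbf g$ of an arbitrary $g\in V$. The bordered determinant vanishes. Expanding it along the new row gives
\begin{equation}\label{rel}
\sum_{i=1}^nh_ig_i=0\qquad\text{for all }g\in V .
\end{equation}
Here the $h_i$ do not depend on $g$ and are not all zero. Each is a minor, or zero, or the constant $1$ when $r=0$. So each is the Fourier transform of a compactly supported complex measure.

Let $\tp h$ be the largest point of the spectrum of $h$, with $\tp0:=-\infty$. Titchmarsh's convolution theorem \cite[Theorem 4.3.3]{Hor} states that $\tp(hg)=\tp h+\tp g$ for such functions. Choose $j$ maximizing $\tp h_j+b_j$. If $g\in V\cap\ker\pi_j$, then $\tp g_i\le b_i-\delta$ for all $i\ne j$. By \eqref{rel},
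\[
\tp h_j+\tp g_j\le\max_{i\ne j}\,(\tp h_i+b_i)-\delta\le\tp h_j+b_j-\delta .
\]
Thus $\tp g_j\le b_j-\delta$, and $g\in\PW(A_\delta)$. The reverse inclusion is clear.
\end{proof}

\subsection{The dimension formula}\label{s33}

\begin{proposition}\label{dimA}
For every band system $A$ and every $p\in[0,1]$, we have $\dim V(A,Z_p)=(|A|-p\lambda)_+$.
\end{proposition}

\begin{proof}
Put $d(p,\delta):=\dim V(A_\delta,Z_p)$. The event that $V(A,Z_p)$ has full rank is translation-invariant, so it has probability $0$ or $1$. It decreases with $p$ and holds at $p=0$. Let $p_0$ be the supremum of the values $p\in[0,1]$ for which it has probability $1$.

We first show that for every admissible $\delta$,
\begin{equation}\label{linear}
d(p,\delta)=(|A|-n\delta-p\lambda)_+\qquad\text{for }0\le p\le p_0 .
\end{equation}
Let $p<p_0$ and suppose that $d(p,\delta)>0$. By ergodicity, $V(A_\delta,Z_p)\ne\{0\}$ almost surely. So its base points form a locally finite set, which is a measurable function of $Z_p$. Enumerate them by $Z_p$-measurable random variables, and let $\tau$ be one of these.

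If $\tau\notin Z_p$, then $\tau$ is not a base point of the larger space $V(A,Z_p)$, by Lemma \ref{full}. Proposition \ref{free} with $a=u$ then shows that $\P(\tau\in Z\setminus Z_p)=0$. Hence Lemma \ref{deriv} applies to $A_\delta$. The Lipschitz function $d(\cdot,\delta)$ starts from $|A|-n\delta$, and has right derivative $-\lambda$ at every point of $[0,p_0)$ where it is positive. This proves \eqref{linear}.

Next we show that $p_0=1$ or $p_0\lambda\ge|A|$. Otherwise, choose an admissible $\delta>0$ with $n\delta<|A|-p_0\lambda$. By \eqref{linear}, $d(p_0,0)-d(p_0,\delta)=n\delta$. By continuity, there is $p\in(p_0,1]$ with
\begin{equation}\label{gap}
d(p,0)-d(p,\delta)>(n-1)\delta .
\end{equation}
Since $p>p_0$, almost surely $V(A,Z_p)$ does not have full rank. For each $j$, the event that the conclusion of Lemma \ref{notfull} holds with this $j$ is translation-invariant. So one deterministic $j$ works almost surely. The restriction of $\pi_j$ to $V(A,Z_p)$ then has kernel $V(A_\delta,Z_p)$, and it takes values in a space of dimension $(n-1)\delta$. By \eqref{rank}, this contradicts \eqref{gap}.

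If $p_0=1$, the proposition is \eqref{linear} with $\delta=0$. If $p_0\lambda\ge|A|$, then $d(p_0,0)=0$, and the formula extends to $p\ge p_0$ by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
Since $S$ is open and has finite measure, there are band systems $A$ with $|S\setminus A|$ arbitrarily small. The projection from $V(S,Z_p)$ to $\PW(S\setminus A)$ has kernel $V(A,Z_p)$. By \eqref{rank} and Proposition \ref{dimA},
\[
(|A|-p\lambda)_+\le\dim V(S,Z_p)\le(|A|-p\lambda)_++|S\setminus A| .
\]
Let $|S\setminus A|\to0$.
\end{proof}

\section{Reconstruction from the crossings}\label{s4}

Theorem \ref{dim} concerns square-integrable functions, whereas the difference of two stationary paths is not expected to be square-integrable. The link is the conditional covariance of $X$ given its signs. Subsection \ref{s41} shows that it belongs to $V(S,Z)$, and Subsection \ref{s42} completes the proof.

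\subsection{The conditional covariance}\label{s41}

Let $\mathcal G:=\sigma(\sgn(X_t-u);t\in\mathbb Q)$. By Lemma \ref{trans}, $Z$ is the set of sign changes of $X-u$. So, up to null sets,
\begin{equation}\label{G}
\mathcal G=\sigma\big(Z,\sgn(X_0-u)\big).
\end{equation}
Let $\mu$ be a regular conditional distribution of $X$ given $\mathcal G$, and let $C(s,t)$ be its covariance function. Almost surely $C$ is continuous, because $\max_{[-k,k]}X^2$ is integrable for every $k$.

We use the following consequence of the inequality of Brascamp and Lieb \cite{BL}. If a nondegenerate Gaussian vector is conditioned to lie in a convex set of positive probability, then the variance of every linear functional can only decrease.

\begin{proposition}\label{cov}
Suppose that $|S|<\infty$. Almost surely, $C(\cdot,t)\in V(S,Z)$ for all $t\in\R$.
\end{proposition}

\begin{proof}
Let $\mathcal G_m$ be generated by the signs of $X-u$ at the first $m$ rationals of an enumeration. Its atoms are given by convex constraints. So $\Var(Y\mid\mathcal G_m)\le\Var Y$ for every finite linear combination $Y$ of values of $X$ at rational times. By martingale convergence, the same holds with $\mathcal G$ in place of $\mathcal G_m$. Using rational coefficients and then continuity, we find that almost surely
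\[
\sum_{i,j}c_i\bar c_jC(t_i,t_j)\le\int\Big|\sum_ic_ie^{2\pi i\xi t_i}\Big|^2f(\xi)\,d\xi
\]
for all finite families of times $t_i$ and complex numbers $c_i$. Complex coefficients are allowed because both covariances are real and symmetric.

Fix $t$. By the Cauchy--Schwarz inequality for the form $C$, the map
\[
\sum_ic_ie^{2\pi i\xi t_i}\longmapsto\sum_ic_iC(t_i,t)
\]
is a well-defined bounded linear functional on a subspace of $L^2(f\,d\xi)$. Hence there is $h\in L^2(f\,d\xi)$ such that
\[
C(s,t)=\int e^{2\pi i\xi s}h(\xi)f(\xi)\,d\xi\qquad\text{for all }s .
\]
Since $f$ is bounded, $hf\in L^2(S)$, and so $C(\cdot,t)\in\PW(S)$.

Finally, $Z$ is $\mathcal G$-measurable. So $\mu$-almost every path equals $u$ on $Z$, and $C(z,t)=0$ for all $z\in Z$.
\end{proof}

\subsection{Proof of the main theorem, and one-bit sampling}\label{s42}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\lambda\ge|S|$. Then $V(S,Z)=\{0\}$ by Theorem \ref{dim}, and $C=0$ by Proposition \ref{cov}. Thus $X$ is $\mathcal G$-measurable. By \eqref{G}, $X=\Psi(Z,\sgn(X_0-u))$ for a measurable map $\Psi$.

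If $u=0$, the same identity holds for $-X$, and so $\sgn(X_0)X=\Psi(Z,1)$. If $u\neq0$, the ergodic theorem shows that $\{t;X_t>u\}$ has density $\P(X_0>u)\neq1/2$. Only one of the two sign patterns compatible with $Z$ has this density. So $\sgn(X_0-u)$ is a function of $Z$, and the first part is proved.

Now suppose that $\lambda<|S|$, where $|S|$ may be infinite. Choose a band system $A$ with $|A|>\lambda$. By Lemma \ref{deriv} and ergodicity, $V(A,Z)\ne\{0\}$ almost surely. Its base points form a locally finite stationary random set, which almost surely does not contain $0$. Proposition \ref{free} with $p=1$ and $\tau=0$ gives $\P(X_0=a)=0$ for every $Z$-measurable $a$. Take for $a$ an atom of maximal mass of the conditional distribution of $X_0$ given $Z$, and $a=0$ if there is none. It follows that there are almost surely no atoms.
\end{proof}

The map $\Phi$ is a limit of posterior means computed from sampled signs. This gives an operational form of the criterion. Let
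\[
\mathcal H_m:=\sigma\big(\sgn(X_{k2^{-m}}-u);k\in\mathbb Z\big).
\]

\begin{corollary}
Assume \eqref{H} and fix $t\in\R$. The mean square error $\E\big(X_t-\E[X_t\mid\mathcal H_m]\big)^2$ tends to $0$ as $m\to\infty$ if $\lambda\ge|S|$. Otherwise it decreases to a strictly positive limit.
\end{corollary}

\begin{proof}
The $\sigma$-fields $\mathcal H_m$ increase to $\mathcal G$ up to null sets. So the error decreases to $\E\Var(X_t\mid\mathcal G)$, which does not depend on $t$ by stationarity. We have just seen that it vanishes if $\lambda\ge|S|$. If $\lambda<|S|$, then $X_0$ is not $\mathcal G$-measurable. Indeed, by \eqref{G} it would otherwise take at most two values given $Z$.
\end{proof}

\begin{remark}
The openness of $S$ is used to construct the rapidly decaying direction in Proposition \ref{free}, and to approximate $S$ by band systems. We do not know what happens when $\{f>0\}$ is a nowhere dense set of positive measure. Also, the proof gives no rate for the decay of the error when $\lambda\ge|S|$.
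\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.}, 12:1454--1508, 2007.

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris. \emph{Geometry of algebraic curves, Vol. I}. Springer, 1985.

\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level sets and extrema of random processes and fields}. Wiley, 2009.

\bibitem{BD} I. Bar-David. An implicit sampling theorem for bounded bandlimited functions. \emph{Information and Control}, 24:36--44, 1974.

\bibitem{BC} F. E. Bond and C. R. Cahn. On sampling the zeros of bandwidth limited signals. \emph{IRE Trans. Inform. Theory}, 4:110--113, 1958.

\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.

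\bibitem{Connes} A. Connes. Sur la th\'eorie non commutative de l'int\'egration. In \emph{Alg\`ebres d'op\'erateurs}, Lecture Notes in Math. 725, pages 19--143. Springer, 1979.

\bibitem{Ghosh} S. Ghosh. Determinantal processes and completeness of random exponentials: the critical case. \emph{Probab. Theory Related Fields}, 163:643--665, 2015.

\bibitem{HN} G. Harder and M. S. Narasimhan. On the cohomology groups of moduli spaces of vector bundles on curves. \emph{Math. Ann.}, 212:215--248, 1975.

\bibitem{Hor} L. H\"ormander. \emph{The analysis of linear partial differential operators I}. Springer, 1983.

\bibitem{Landau} H. J. Landau. Necessary density conditions for sampling and interpolation of certain entire functions. \emph{Acta Math.}, 117:37--52, 1967.

\bibitem{Logan} B. F. Logan. Information in the zero crossings of bandpass signals. \emph{Bell System Tech. J.}, 56:487--510, 1977.

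\bibitem{MUP} D. Marr, S. Ullman and T. Poggio. Bandpass channels, zero-crossings, and early visual information processing. \emph{J. Opt. Soc. Amer.}, 69:914--916, 1979.

\bibitem{Mar} G. Maruyama. The harmonic analysis of stationary stochastic processes. \emph{Mem. Fac. Sci. Kyushu Univ. Ser. A}, 4:45--106, 1949.

\bibitem{OU} A. M. Olevskii and A. Ulanovskii. \emph{Functions with disconnected spectrum}. University Lecture Series 65. Amer. Math. Soc., 2016.

\bibitem{Rice} S. O. Rice. Mathematical analysis of random noise. \emph{Bell System Tech. J.}, 23:282--332, 1944, and 24:46--156, 1945.

\end{thebibliography}

\end{document}
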